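\documentclass{amsart}
\usepackage{mathrsfs,amsmath,amsthm,amssymb}

\newtheorem{thm}{\textsc{Theorem}}[section]
\newtheorem{lem}[thm]{\textsc{Lemma}}
\newtheorem{cor}[thm]{\textsc{Corollary}}
\newtheorem{pro}[thm]{\textsc{Proposition}}
\theoremstyle{definition}
\newtheorem{rem}{\textsc{Remark}}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cc}[1]{\mathscr{#1}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On Calabi--Yau manifolds swept out by elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lang's conjecture predicts that a variety with trivial canonical class is swept out by images of abelian varieties. We prove this, with elliptic curves, for every smooth Calabi--Yau complete intersection that is invariant under a reflection. This includes the Fermat quintic threefold and the smooth members of the Dwork family in every dimension. We also prove it for every Calabi--Yau manifold that is a ramified double cover of a smooth variety.
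\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq 2$ whose canonical class is numerically trivial. We call such an $X$ a Calabi--Yau manifold. We say that $X$ is \emph{swept out by elliptic curves} if there are a smooth projective family of genus one curves $\cc{C}\rightarrow T$ and a dominant morphism $\cc{C}\rightarrow X$ that is non-constant on the fibres. A conjecture of Lang \cite{La}, in the form discussed by Voisin in \cite{V1}, predicts that every variety which is not of general type is swept out by non-constant images of abelian varieties. It implies Kobayashi's conjecture \cite{Kob} that such a variety is not measure hyperbolic.

For K3 surfaces this is the theorem of Bogomolov and Mumford (see \cite{MM}, \cite{GG}). In higher dimension it is clear when $X$ is fibred in abelian varieties, and little is known when the Picard number is one. Voisin \cite{V1} showed that double covers of $\PP^n$ branched along a hypersurface of degree $2n+2$ are swept out by elliptic curves, using lines with many tangencies to the branch locus. In \cite{V2} she showed that a general hypersurface of degree $n+2$ in $\PP^{n+1}$ is not swept out by abelian varieties of dimension at least two. She also showed that a covering family of elliptic curves on the general quintic threefold would contradict Clemens' finiteness conjecture \cite{Cl}.

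This leaves the following problems:
\begin{itemize}
\item[1)] Does the result on double covers hold over bases other than $\PP^n$?
\item[2)] For $n\geq 3$, does any smooth hypersurface of degree $n+2$ in $\PP^{n+1}$ satisfy Lang's conjecture? Does the Fermat quintic threefold?
\item[3)] What happens for the general hypersurface of degree $n+2$?
\end{itemize}

We answer 1) and 2) in the affirmative, in all dimensions. To our knowledge no example as in 2) was known. Problem 3) remains open.

\begin{thm}\label{thinv}
Let $X$ be a Calabi--Yau manifold, $\iota$ an involution of $X$ and $Y=X/\iota$. Suppose that a general point of $Y$ lies on a complete rational curve contained in the smooth locus of $Y$. Then $X$ is swept out by elliptic curves.
\end{thm}

If $Y$ is smooth and the branch divisor $B$ is not empty, then $-K_Y\equiv \frac12 B$, so $Y$ is uniruled by the criterion of Miyaoka and Mori \cite{MiMo}. This settles problem 1).

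\begin{cor}\label{cordouble}
A Calabi--Yau manifold which is a ramified double cover of a smooth projective variety is swept out by elliptic curves.
\end{cor}

\begin{rem}
Theorem \ref{thinv} also applies to singular quotients. For instance, a smooth threefold of degree $10$ in $\PP(1,1,1,2,5)$ is a double cover of $\PP(1,1,1,2)$, and the curves parametrized by general binary forms of degrees $1,1,1,2$ avoid the vertex. In view of Miyanishi's conjecture (see \cite{KM}), one expects the hypothesis of the theorem to hold whenever $\iota$ fixes a divisor. We do not prove this.
\end{rem}

The next theorem deals with problem 2).

\begin{thm}\label{thci}
Let $X\subset\PP^N$ be a smooth complete intersection of dimension at least two, defined by forms $F_1,\dots,F_h$ of degrees $d_j\geq 2$ with $\sum d_j=N+1$. Suppose that the $F_j$ lie in $\CC[f_0,\dots,f_N]$, where $f_0,\dots,f_N$ are forms without a common zero in $\PP^N$ whose list of degrees is one of the following:
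\[
\mathrm{a)}\ (1,\dots,1,2),\qquad \mathrm{b)}\ (1,\dots,1,2,2),\qquad \mathrm{c)}\ (1,\dots,1,3).
\]
Then every point of $X$ lies on a curve in $X$ of degree at most four and geometric genus at most one, and $X$ is swept out by elliptic curves.
\end{thm}

By a \emph{reflection} we mean a linear involution of $\PP^N$ that fixes a hyperplane pointwise. The exchange of two coordinates is an example.

\begin{cor}\label{cordwork}
Every smooth Calabi--Yau complete intersection which is invariant under a reflection is swept out by elliptic curves. In particular this holds, for every $n\geq 2$, for the Fermat hypersurface of degree $n+2$ and for all other smooth members of the Dwork family
\[
x_0^{n+2}+\dots+x_{n+1}^{n+2}=\psi\, x_0x_1\cdots x_{n+1}.
\]
\end{cor}

\begin{rem}
A quintic threefold with a reflection has an equation $x_4^4\ell+x_4^2c+q=0$, where $\ell,c,q$ are forms of degrees $1,3,5$ in $x_0,\dots,x_3$. These threefolds depend on $4+20+56-17=63$ moduli, out of $101$. In cases b) and c) of Theorem \ref{thci} no symmetry of $X$ is assumed.
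\end{rem}

\begin{rem}
Covering families of genus one curves are a standard tool for proving potential density of rational points; see \cite{CT} for a recent example built from tangent lines. We have no control over the arithmetic of the varieties that parametrize our curves, and we make no claim about rational points.
\end{rem}

Sections 2 and 3 collect what we need on curves of small genus and on spaces of morphisms. In Section 4 we prove Theorem \ref{thinv} by descent on the number of points at which a rational curve meets the branch divisor with odd multiplicity. Theorem \ref{thci} and its corollary are proved in Section 5, by constructing lines and conics in weighted projective spaces. Section 6 gives the consequences for Kobayashi's conjectures, and the appendix treats cyclic triple covers.

\section{Geometric preliminaries}

We work over $\CC$. A curve in a variety is integral and complete, and its genus is that of its normalization. We use repeatedly that a variety of dimension $d$ is not a countable union of constructible subsets of dimension less than $d$.

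\subsection{Curves of genus at most one}

\begin{lem}\label{countable}
Let $X$ be a Calabi--Yau manifold which is not swept out by elliptic curves. Then the curves of genus at most one in $X$ are contained in a countable union of proper closed subsets.
\end{lem}

\noindent\textbf{Proof:} The Hilbert scheme of $X$ has countably many components. After stratifying it, the normalizations of the curves in question are the fibres of countably many smooth projective families with a morphism to $X$. A family of genus zero does not dominate $X$, because $K_X$ is nef and so $X$ is not uniruled. A family of genus one does not dominate $X$ by hypothesis. \qed

\begin{lem}\label{closed}
Let $T$ be a variety and $\cc{X}\subset T\times\PP^N$ a closed subset. The set of $(t,p)\in\cc{X}$ such that $p$ lies on a curve in $\cc{X}_t$ of degree at most four and genus at most one is Zariski closed.
\end{lem}

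\noindent\textbf{Proof:} For $g\leq 1$ and $1\leq d\leq 4$, the space $\overline{M}_{g,1}(\PP^N,d)$ of pointed stable maps is projective \cite{FP}. The pairs $(t,f)$ such that $f$ has image in $\cc{X}_t$ form a closed subset of $T\times\overline{M}_{g,1}(\PP^N,d)$, whose image in $\cc{X}$ under evaluation is closed. The image of such an $f$ is a connected union of curves of genus at most one and degree at most four. Hence the set in the statement is the union of these finitely many closed sets. \qed

\subsection{Degeneration of hyperelliptic curves}\label{hyp}

Let $T$ be a smooth affine curve with a point $0$, and let $k$ be even. Let $a_1,\dots,a_k$ be regular functions on $T$ whose values are distinct at each $t\neq0$. Consider the double cover $\cc{C}\rightarrow\PP^1\times T$ given by
\[
w^2=\prod_{i=1}^k\bigl(u-a_i(t)\bigr).
\]
It is a normal surface, and it is \'etale along $u=\infty$. We call $u_0\in\Aff^1$ a \emph{cluster of size} $j\geq1$ if exactly $j$ of the $a_i(0)$ are equal to $u_0$. The normalization of the fibre $\cc{C}_0$ is the double cover of $\PP^1$ branched at the clusters of odd size. It is disconnected if there are none.

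\begin{lem}\label{cluster}
Let $\cc{C}'\rightarrow\cc{C}$ be a proper birational morphism with $\cc{C}'$ smooth. Let $z\in\cc{C}_0$ be the point above a cluster $u_0$ of size $j\leq4$. Then the fibre of $\cc{C}'$ over $z$ is connected, and every curve in it has genus at most one.
\end{lem}

\noindent\textbf{Proof:} Connectedness follows from Zariski's main theorem. A curve of positive genus over $z$ already appears on the minimal resolution, which depends only on the analytic germ $(\cc{C},z)$. Say $a_1(0)=\dots=a_j(0)=u_0$. Units have local square roots, so the same germ occurs on the surface
\[
w^2=p(u)\prod_{i\leq j}\bigl(u-a_i(t)\bigr),
\]
where $p$ has degree $4-j$ and simple roots different from $u_0$. This surface is fibred in curves of genus one. On its resolution, every component of a fibre has genus at most one. \qed

\section{Preliminaries on spaces of morphisms}

\subsection{Two results of Mori}

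The first statement below is \cite[Theorem II.1.7]{Ko}. The second is bend-and-break, see \cite[Proposition 3.1]{De}.

\begin{lem}\label{mori}
\begin{itemize}
\item[i)] Let $Y$ be a smooth quasi-projective variety and $\gamma:\PP^1\rightarrow Y$ a morphism with $\gamma(\infty)=y$. Every irreducible component of $\Mor(\PP^1,Y;\infty\mapsto y)$ through $\gamma$ has dimension at least $-K_Y\cdot\gamma$.
\item[ii)] Let $X$ be a projective variety and $x\in X$ a point lying on no rational curve. Let $C$ be a smooth connected projective curve and $c\in C$. Then there are at most countably many morphisms $C\rightarrow X$ sending $c$ to $x$.
\end{itemize}
\end{lem}

\subsection{Rational curves with prescribed tangencies}

\begin{lem}\label{upper}
Let $Y$ be a smooth projective variety of dimension $n$ and $D\subset Y$ a smooth divisor. Fix positive integers $m_1,\dots,m_s$. Let $M\subset\Mor(\PP^1,Y)$ be an irreducible locally closed subset such that every $\gamma\in M$ satisfies $\gamma(\infty)\notin D$ and $\gamma^*D=\sum m_ia_i$ for some distinct points $a_i$. If the map $M\rightarrow Y$, $\gamma\mapsto\gamma(\infty)$, is dominant, then
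\[
\dim M\leq n-K_Y\cdot\gamma-\sum_i(m_i-1).
\]
\end{lem}

\noindent\textbf{Proof:} Give $M$ its reduced structure and take $\gamma\in M$ general, so that $M$ and the evaluation map are smooth at $\gamma$. The number of points in the support of $\gamma^*D$ is constant on $M$. Hence near $\gamma$ the $a_i$ are holomorphic functions on $M$.

Let $z$ be a local equation of $D$ at $\gamma(a_i)$. Along an arc $\gamma_t$ in $M$, the function $z\circ\gamma_t$ is a unit times $(u-a_i(t))^{m_i}$. Its derivative in $t$ vanishes to order at least $m_i-1$ at $a_i$. Thus $T_\gamma M\subset H^0(\cc{E})$, where $\cc{E}\subset\gamma^*T_Y$ is the subsheaf of those $v$ for which $dz(v)$ vanishes to order at least $m_i-1$ at each $a_i$.

The bundle $\cc{E}$ has rank $n$ and degree $-K_Y\cdot\gamma-\sum(m_i-1)$. Its sections generate its fibre at $\infty$, because the evaluation map is smooth. So $\cc{E}$ is a sum of line bundles of non-negative degree, and $h^0(\cc{E})=n+\deg\cc{E}$. \qed

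\section{Proof of Theorem \ref{thinv}}

We argue by contradiction. \emph{Throughout this section we assume that $X$ is not swept out by elliptic curves.} A rational curve in $Y$ pulls back to a hyperelliptic curve in $X$, and we lower its genus by making two branch points collide.

The difficulty is that the curve may break in the limit, and its pieces may run into the singular locus of $Y$. We therefore keep only the component carrying the marked point, as in Kapranov's model of $\overline{M}_{0,k+1}$ \cite{Ka}, and control it by counting dimensions. A related refinement of bend-and-break appears in \cite{JLR}.

\subsection{A key proposition}

Let $\wt X$ be the blow up of $X$ along the components of the fixed locus of $\iota$ of codimension at least two. The involution lifts to $\wt X$, and its fixed locus there is a smooth divisor. Hence $\wt Y=\wt X/\iota$ is smooth, and $\pi:\wt X\rightarrow\wt Y$ is a double cover branched along a smooth divisor $D=\sum D_j$.

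Each $D_j$ comes from a component of the fixed locus in $X$, whose codimension we denote by $c_j$. Write $D=B+E$, where $B$ is the sum of the $D_j$ with $c_j=1$. Then $\wt Y\setminus E$ is the smooth locus of $Y$. We have
\[
\pi^*\Bigl(K_{\wt Y}+\tfrac12D\Bigr)\equiv K_{\wt X}\equiv\pi^*\sum_j\frac{c_j-1}{2}D_j,
\]
and therefore
\begin{equation}\label{canonical}
-K_{\wt Y}\equiv\sum_j\Bigl(1-\frac{c_j}{2}\Bigr)D_j.
\end{equation}

Let $\gamma:\PP^1\rightarrow\wt Y$ be a morphism, possibly constant, with $\gamma(\infty)\notin D$. For $a\in\gamma^{-1}(D)$ let $m(a)$ be its multiplicity in $\gamma^*D$, and put $c(a)=c_j$ if $\gamma(a)\in D_j$. Define
\[
k(\gamma)=\#\{a;\ m(a)\text{ is odd}\},\qquad
\delta(\gamma)=\sum_{a\in\gamma^{-1}(D)}\Bigl(1-\frac{m(a)c(a)}{2}\Bigr).
\]
The normalized pull-back of $\pi$ by $\gamma$ is branched exactly at the points with $m(a)$ odd, so $k(\gamma)$ is even. A point with $m(a)$ odd contributes at most $\frac12$ to $\delta(\gamma)$, and a point with $m(a)$ even contributes at most $0$. In both cases the inequality is strict if $c(a)\geq2$. Thus
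\begin{equation}\label{delta}
\delta(\gamma)\leq\tfrac12k(\gamma),\quad\text{with equality only if }\gamma(\PP^1)\cap E=\emptyset .
\end{equation}

Partition the set of these morphisms into countably many irreducible locally closed subsets on which the list of pairs $(m(a),c(a))$ is constant. We call them \emph{strata}. By \eqref{canonical} we have $-K_{\wt Y}\cdot\gamma-\sum(m(a)-1)=\delta(\gamma)$. So, by Lemma \ref{upper}, a stratum on which $\gamma\mapsto\gamma(\infty)$ is dominant has dimension at most $n+\delta(\gamma)$.

By Lemma \ref{countable} there is an $\iota$-invariant countable union $\Sigma$ of proper closed subsets of $X$ which contains the fixed locus of $\iota$ and all curves of genus at most one. Let $\overline\Sigma\subset\wt Y$ be the preimage of the image of $\Sigma$ in $Y$. It is a countable union of proper closed subsets, and it contains $D$.

We fix a very general point $x\in X$, with image $y\in\wt Y$, such that:
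\begin{itemize}
\item[i)] $y\notin\overline\Sigma$;
\item[ii)] in each stratum, the set of $\gamma$ with $\gamma(\infty)=y$ is empty or has dimension at most $\delta(\gamma)$;
\item[iii)] $y$ lies on a rational curve disjoint from $E$.
\end{itemize}
We call $\gamma:\PP^1\rightarrow\wt Y$ \emph{admissible} if it is non-constant, $\gamma(\infty)=y$ and $\gamma(\PP^1)\cap E=\emptyset$. An admissible $\gamma$ has $k(\gamma)\geq6$, since otherwise its pull-back gives a curve of genus at most one through $x$.

\begin{pro}\label{key}
If $\gamma$ is admissible, then there is an admissible $\gamma_0$ with $k(\gamma_0)=k(\gamma)-2$.
\end{pro}

\noindent\textbf{Proof:} Put $k=k(\gamma)$. There are three steps.

\medskip
\textbf{1) Moving the branch points.} Write $\gamma^*B=a_1+\dots+a_k+2A$, where the $a_i\in\Aff^1$ are distinct and $A$ is an effective divisor of degree $l$ on $\Aff^1$. By \eqref{canonical} we have $-K_{\wt Y}\cdot\gamma=\frac k2+l$. Let $V$ be the variety of triples
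\[
(\gamma',a',A')\in\Mor(\PP^1,\wt Y\setminus E;\infty\mapsto y)\times\Aff^k\times\Sym^l\Aff^1
\]
such that $\gamma'^*B=\sum a_i'+2A'$. This condition is an equality of two monic polynomials of degree $k+2l$. By Lemma \ref{mori} i), some irreducible component of $V$ through $(\gamma,a,A)$ has dimension at least
\[
\Bigl(\frac k2+l\Bigr)+k+l-(k+2l)=\frac k2 .
\]
Let $M$ be the open part of this component on which the $a_i'$ are distinct.

The projection $M\rightarrow\Aff^k$ has countable, hence finite, fibres. Indeed, $\gamma'$ lifts to a morphism from the curve $w^2=\prod(u-a_i')$ to $X$ which sends a chosen point over $\infty$ to $x$. This lift determines $\gamma'$ and $A'$, and Lemma \ref{mori} ii) applies. So the closure $W\subset\Aff^k$ of the image of $M$ has dimension at least $k/2$.

The connected group of homotheties of $\Aff^1$ acts on $V$ by reparametrization and preserves $M$. Hence $W$ is a cone. The set $W_0=W\cap\{a_1=a_2\}$ then contains the origin, and
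\begin{equation}\label{lower}
\dim W_0\geq\frac k2-1 .
\end{equation}

\medskip
\textbf{2) The limit curve.} Let $a^0\in W_0$. Choose a smooth pointed curve $(T,0)$ and a morphism $T\setminus\{0\}\rightarrow M$ along which $a(t)$ tends to $a^0$. The pull-back of $\pi$ to $\PP^1_{\CC(T)}$ is birational to $w^2=\lambda\prod(u-a_i(t))$ for some $\lambda\in\CC(T)^*$. After replacing $T$ by a double cover we may take $\lambda=1$. We obtain a surface $\cc{C}$ as in Subsection \ref{hyp} and a rational map $f:\cc{C}\dashrightarrow X$ which intertwines $w\mapsto-w$ with $\iota$. Let $\cc{C}'\rightarrow\cc{C}$ be a resolution on which $f$ becomes a morphism.

Since $\cc{C}$ is normal, $f$ is defined at the generic points of $\cc{C}_0$. It induces an equivariant morphism $f_0:C_0\rightarrow X$ on the normalization $C_0$ of $\cc{C}_0$, and hence a morphism $\gamma_0:\PP^1\rightarrow Y$.

One of the two sections of $\cc{C}\rightarrow T$ over $u=\infty$ is mapped to $x$. The surface $\cc{C}$ is smooth along it. So the fibre of $\cc{C}'$ over the point where this section meets $\cc{C}_0$ is a point or a connected union of rational curves. Its image in $X$ contains $x$, which lies on no rational curve, and so equals $\{x\}$. It follows that $\gamma_0(\infty)$ is the image of $x$. In particular $\gamma_0$ lifts uniquely to $\wt Y$. We denote the lift again by $\gamma_0$, so that $\gamma_0(\infty)=y$.

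We claim that the clusters of $a^0$ have the following two properties.
\begin{itemize}
\item[(A)] The clusters of odd size are exactly the points of odd multiplicity in $\gamma_0^*D$.
\item[(B)] The clusters of size $2$ or $4$ lie in $\gamma_0^{-1}(\overline\Sigma)$.
\end{itemize}
The morphism $f_0$ is equivariant, and the image of $\gamma_0$ is not contained in $D$. Hence $C_0$ is the normalized pull-back of $\pi$ by $\gamma_0$. This gives (A), also when $\gamma_0$ is constant.

For (B), let $P_+$ and $P_-$ be the points of $C_0$ over such a cluster. They lie over the same point $z\in\cc{C}_0$. The image in $X$ of the fibre of $\cc{C}'$ over $z$ is connected and contains $f_0(P_+)$ and $f_0(P_-)=\iota f_0(P_+)$. If this image is a point, then $f_0(P_+)$ is fixed by $\iota$. Otherwise $f_0(P_+)$ lies on a curve of genus at most one, by Lemma \ref{cluster}. In both cases $f_0(P_+)\in\Sigma$.

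\medskip
\textbf{3) Counting dimensions.} Call a cluster \emph{large} if its size is even and at least six, and let $r$ be the number of large clusters of $a^0$. By (A) and (B), every other cluster is mapped by $\gamma_0$ into one of the closed sets that make up $\overline\Sigma$. None of these sets contains $y$, so each has finite preimage under $\gamma_0$.

We attach to $a^0$ the following discrete data: the partition of $\{1,\dots,k\}$ given by the clusters, the stratum of $\gamma_0$, and one such closed set for each cluster that is not large. There are countably many possibilities. For fixed data, the pairs $(\gamma_0,a^0)$ satisfying these conditions form a variety of dimension at most $\delta(\gamma_0)+r$, by property ii) of $y$. The images of these varieties in $\Aff^k$ cover $W_0$. By \eqref{lower} we can therefore choose $a^0$ and $\gamma_0$ with
\[
\frac k2-1\leq\delta(\gamma_0)+r .
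\]

Put $k_0=k(\gamma_0)$. By (A) this is the number of clusters of odd size, so $k_0+6r\leq k$. Since $a_1^0=a_2^0$, we also have $k_0\leq k-2$. Using \eqref{delta} we get
\[
\frac k2-1\leq\frac{k_0}{2}+r\leq\frac k2-2r,
\]
which forces $r=0$. Then
\[
\frac k2-1\leq\delta(\gamma_0)\leq\frac{k_0}{2}\leq\frac k2-1 .
\]
Hence $k_0=k-2>0$, so $\gamma_0$ is not constant. Equality holds in \eqref{delta}, so $\gamma_0$ avoids $E$. \qed

\subsection{Proof of Theorem \ref{thinv}}

By property iii) of $y$ there is an admissible morphism. Applying Proposition \ref{key} to one with $k(\gamma)$ minimal gives a contradiction. \qed

\section{Proof of Theorem \ref{thci} and Corollary \ref{cordwork}}

The forms $f_i$ define a finite map from $X$ to a weighted complete intersection. We find conics or lines on the latter and pull them back. Preimages of rational curves with trivial normal bundle under finite maps were studied, for a different purpose, by Hwang and Mok \cite{HM}. The argument below does not use Theorem \ref{thinv}.

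Let $w_i=\deg f_i$, and let $S=\CC[y_0,\dots,y_N]$ be graded by $\deg y_i=w_i$. Put $\cc{G}=\bigoplus_jS_{d_j}$. The map $f=(f_0,\dots,f_N):\CC^{N+1}\rightarrow\CC^{N+1}$ is finite and surjective. For $G\in\cc{G}$ let $X_G\subset\PP^N$ be the zero set of $G\circ f$. By hypothesis $X$ is one of the $X_G$. We write $V_m$ for the space of binary forms of degree $m$ in $s,t$.

\subsection{Construction of rational curves}\label{construction}

In each case we choose an integer $e$, a tuple $\gamma^0\in\bigoplus_iV_{ew_i}$, and homogeneous elements $g_1,\dots,g_{N-1}\in S$ that vanish on $\gamma^0$.

\medskip
\noindent\textbf{a) Degrees $(1,\dots,1,2)$.} Take $e=2$ and $\gamma^0=(s^2,st,t^2,0,\dots,0)$. The $g_l$ are $y_0y_2-y_1^2$ and $y_3,\dots,y_N$. Two of them have degree two and the others have degree one.

\medskip
\noindent\textbf{b) Degrees $(1,\dots,1,2,2)$.} Take $e=1$ and $\gamma^0=(s,t,0,\dots,0)$. The $g_l$ are $y_2,\dots,y_N$. Their degrees are as in a).

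\medskip
\noindent\textbf{c) Degrees $(1,\dots,1,3)$.} Take $e$, $\gamma^0$ and the $g_l$ as in b). Now one $g_l$ has degree three and the others have degree one. In this case some $d_j$ is at least three, since otherwise $X$ would be a singular cone.

\medskip
Let $u_l=\deg g_l$. In all three cases $\sum u_l=N+1$, and the following hold.
\begin{itemize}
\item[i)] Substitution of $\gamma^0$ maps $S_m$ onto $V_{em}$ for every $m\geq0$.
\item[ii)] The linear map
\[
\bigoplus_iV_{ew_i-1}\rightarrow\bigoplus_lV_{eu_l-1},\qquad v\mapsto\Bigl(\sum_i\frac{\partial g_l}{\partial y_i}(\gamma^0)\,v_i\Bigr)_l
\]
is surjective. For the conic in a) this says that $t^2V_1+stV_1+s^2V_1=V_3$, and the rest is clear.
\item[iii)] There is a partition $\{1,\dots,N-1\}=I_1\sqcup\dots\sqcup I_h$ with $\sum_{l\in I_j}u_l=d_j$. To get it when $h\geq2$, put the indices with $u_l>1$ into different parts $I_j$ with $d_j\geq u_l$, and fill up with the remaining indices.
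\end{itemize}

Put $y^0=\gamma^0(1,0)=(1,0,\dots,0)$.

\begin{lem}\label{deform}
There is $G^0\in\cc{G}$ with $G^0(\gamma^0)=0$ and with the following property. For every $(G,y)$ close to $(G^0,y^0)$ in the analytic topology and satisfying $G(y)=0$, there is $\gamma\in\bigoplus_iV_{ew_i}$ close to $\gamma^0$ such that $G(\gamma)=0$ and $\gamma(1,0)=y$.
\end{lem}

\noindent\textbf{Proof:} For $l\in I_j$ let $b_l$ be the sum of the $u_{l'}$ with $l'\in I_j$ and $l'<l$. By i) there is $H_l\in S_{d_j-u_l}$ with
\[
H_l(\gamma^0)=s^{eb_l}t^{e(d_j-u_l-b_l)} .
\]
Put $G_j^0=\sum_{l\in I_j}H_lg_l$. The space $H_l(\gamma^0)V_{eu_l-1}$ is spanned by the monomials of degree $ed_j-1$ in which the exponent of $s$ lies between $eb_l$ and $e(b_l+u_l)-1$. Hence
\begin{equation}\label{tile}
V_{ed_j-1}=\bigoplus_{l\in I_j}H_l(\gamma^0)\,V_{eu_l-1}.
\end{equation}

Write $\gamma_i=y_is^{ew_i}+tv_i$ with $v_i\in V_{ew_i-1}$, and consider the polynomial map
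\[
\Phi(G,y,v)=\Bigl(\frac{G_j(\gamma)-G_j(y)s^{ed_j}}{t}\Bigr)_j\in\bigoplus_jV_{ed_j-1}.
\]
It vanishes at the point corresponding to $(G^0,\gamma^0)$. Since $g_l(\gamma^0)=0$, its derivative in $v$ at that point is the map in ii) followed by $(z_l)\mapsto\bigl(\sum_{l\in I_j}H_l(\gamma^0)z_l\bigr)_j$. This derivative is surjective by ii) and \eqref{tile}. By the implicit function theorem, $\Phi(G,y,v)=0$ has a nearby solution $v$ for all $(G,y)$ close to $(G^0,y^0)$. When $G(y)=0$ this means that $G(\gamma)=0$. \qed

\subsection{Genus of the preimages}

\begin{lem}\label{genus}
For $\gamma$ close to $\gamma^0$, the set $\Gamma=\{[p]\in\PP^N;\ f(p)\in\gamma(\CC^2)\}$ is a finite union of curves of degree at most four and genus at most one.
\end{lem}

\noindent\textbf{Proof:} The coordinates of weight one of $\gamma$ embed $\PP^1$ as a smooth conic in case a), and as a line in cases b) and c). Each of the other coordinates of $\gamma$ is then a form in those of weight one. So $\gamma(\CC^2)$ is the zero set of $N-1$ homogeneous elements of $S$, of degrees $u_1,\dots,u_{N-1}$.

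Since $f$ is finite, $\Gamma$ has pure dimension one. It is the intersection of two quadrics in a $\PP^3$ in cases a) and b), and a plane cubic in case c). A curve of degree at most four has genus at most one unless it is a plane quartic. If $\Gamma$ contained a plane quartic, both quadrics would contain its plane, which is impossible. \qed

\subsection{Proof of Theorem \ref{thci} and Corollary \ref{cordwork}}

Let
\[
\cc{X}=\{(G,[p])\in\cc{G}\times\PP^N;\ G(f(p))=0\}.
\]
We first check that $\cc{X}$ is irreducible. Let $\Lambda\subset\PP^N$ be the common zero set of the linear $f_i$. Over $\PP^N\setminus\Lambda$ the set $\cc{X}$ is a vector bundle. Every component of $\cc{X}$ has codimension at most $h\leq N-2$ in $\cc{G}\times\PP^N$, whereas $\cc{G}\times\Lambda$ has codimension at least $N-1$. So there is no other component.

Choose $p^0$ with $f(p^0)=y^0$. Let $(G,[p])\in\cc{X}$ be close to $(G^0,[p^0])$. Lemma \ref{deform}, applied to $y=f(p)$, gives a $\gamma$ for which $[p]\in\Gamma\subset X_G$. By Lemma \ref{genus}, the point $[p]$ lies on a curve in $X_G$ of degree at most four and genus at most one.

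This property holds on a non-empty analytic open subset of $\cc{X}$, and it is Zariski closed by Lemma \ref{closed}. Hence it holds on all of $\cc{X}$, and in particular at every point of $X$. By Lemma \ref{countable}, $X$ is swept out by elliptic curves. This proves Theorem \ref{thci}.

For the corollary, choose coordinates in which the reflection is $x_N\mapsto-x_N$. The ideal of $X$ is prime and does not contain $x_N$. We may choose minimal generators that are even or odd in $x_N$. An odd one would be $x_N$ times another element of the ideal, contradicting minimality. So the generators lie in $\CC[x_0,\dots,x_{N-1},x_N^2]$, and case a) applies. The Dwork family is invariant under the exchange of $x_0$ and $x_1$. \qed

\begin{rem}
The Fermat quintic also falls under case b), and curves of that type can be written down. Put $(x_0,x_1,x_2,x_3)=(u+v,u-v,u'+v',u'-v')$. The equation becomes
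\[
u(u^2+v^2)^2+u'(u'^2+v'^2)^2=\tfrac1{10}\bigl(8u^5+8u'^5-x_4^5\bigr).
\]
On the hyperplane $x_4=\lambda u+\mu u'$, factor the right hand side as $\prod_{i=1}^5(\alpha_i^2u+\beta_i^2u')$. Define binary quadratic forms $Q,Q'$ by
\[
\prod_i(\alpha_is+\beta_it)=sQ(s^2,-t^2)+tQ'(s^2,-t^2).
\]
The right hand side then equals $uQ^2+u'Q'^2$. So, for all $\lambda$ and $\mu$, the Fermat quintic contains the intersection of this hyperplane with the quadrics $u^2+v^2=Q(u,u')$ and $u'^2+v'^2=Q'(u,u')$.
\end{rem}

\section{Corollaries in complex analysis}

The Kobayashi pseudodistance $d_X$ is the largest pseudodistance on $X$ for which all holomorphic maps from the Poincar\'e disc $\Delta$ are distance decreasing. The Kobayashi--Eisenman pseudovolume $\Psi_X$ at a point $x$ is the infimum of the push-forwards of the Poincar\'e volume form at the origin, taken over all holomorphic maps $(\Delta^n,0)\rightarrow(X,x)$ that are unramified at $0$. Kobayashi's conjectures \cite{Kob} predict that both degenerate on a Calabi--Yau manifold. The deduction of the next statement from a covering family is standard, see \cite{GG} and \cite{V1}.

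\begin{cor}
Let $X$ be as in Theorem \ref{thinv} or Theorem \ref{thci}. Then $\Psi_X$ vanishes on a dense Zariski open subset of $X$, so $X$ is not measure hyperbolic. If $X$ has Picard number one, then $d_X$ is identically zero. In particular both conclusions hold for the smooth members of the Dwork family of dimension $n\geq3$.
\end{cor}

\noindent\textbf{Proof:} Let $\cc{C}\rightarrow T$ be a family of elliptic curves sweeping out $X$. After cutting and shrinking $T$, we may assume that $T$ is smooth and $\varphi:\cc{C}\rightarrow X$ is generically finite and dominant. Let $z\in\cc{C}$ be a point at which $\varphi$ is \'etale. A local section through $z$ and the exponential maps of the fibres give a holomorphic map $\Delta^{n-1}\times\CC\rightarrow X$ which sends $0$ to $\varphi(z)$ and is unramified there. Rescaling the last coordinate shows that $\Psi_X$ vanishes at $\varphi(z)$.

Compactify the family by stable maps. Its members are then connected unions of curves of genus at most one, and $d_X$ vanishes on each of them. By Campana's quotient theorem (\cite{Ca}, \cite[Theorem IV.4.16]{Ko}), there are a dense open $X^0\subset X$ and a proper surjective morphism $q:X^0\rightarrow Z$ whose fibres are equivalence classes for the relation of being joined by a chain of members.

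Suppose that $\dim Z>0$. The closure of the preimage of a general divisor of $Z$ is a non-zero effective divisor on $X$. It is disjoint from a general fibre of $q$, and that fibre contains a complete curve. This is impossible if the Picard number is one. In that case $Z$ is a point, so $d_X$ vanishes on $X^0\times X^0$, and everywhere by continuity. Complete intersections of dimension at least three have Picard number one by the Lefschetz theorem. \qed

\appendix
\section{Cyclic triple covers}

Over a smooth base, the method of Section 4 also applies to covers of degree three.

\begin{pro}
Let $Y$ be a smooth projective variety, $L$ a line bundle on $Y$ and $B\in|3L|$ a smooth non-empty divisor. If the associated cyclic triple cover $X\rightarrow Y$ is a Calabi--Yau manifold, then it is swept out by elliptic curves.
\end{pro}

\noindent\textbf{Proof:} Suppose it is not. By Lemma \ref{countable} there is a point $x\in X$ which lies on no curve of genus at most one and whose image $y$ is not on $B$. We have $-K_Y\equiv2L$, so $Y$ is uniruled by \cite{MiMo}. Choose a non-constant $\gamma:\PP^1\rightarrow Y$ with $\gamma(\infty)=y$, of minimal degree with respect to an ample class, and put $l=L\cdot\gamma$. A cyclic triple cover of $\PP^1$ with at most three branch points has components of genus at most one. Hence $l\geq2$.

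Let $M$ be a component of $\Mor(\PP^1,Y;\infty\mapsto y)$ through $\gamma$. By Lemma \ref{mori}, we have $\dim M\geq2l$, and the map $M\rightarrow\Sym^{3l}\Aff^1=\Aff^{3l}$, $\gamma'\mapsto\gamma'^*B$, has finite fibres. The closure $W$ of its image is stable under homotheties of $\Aff^1$, so it contains the divisor $3l\cdot(0)$. So does the irreducible closed set
\[
W'=\{A_1+3A_2;\ \deg A_1=3,\ \deg A_2=l-1\},
\]
which has dimension $l+2$. Therefore $\dim(W\cap W')\geq2l+(l+2)-3l=2$, and there is $A\in W\cap W'$ whose support has at least two points.

Choose a one-parameter family in $M$ whose divisors tend to $A$, and resolve the resulting rational map $\PP^1\times T\dashrightarrow Y$ by blowing up points. The special fibre is a tree of rational curves whose image contains $y$. By minimality of the degree, exactly one of its components is not contracted.

Suppose that this component is exceptional, lying over $(u_0,0)$. Then $(u_0,0)$ is the only point of indeterminacy. If $u_0\neq\infty$, the rest of $\PP^1\times\{0\}$ is mapped to $y\notin B$, so $A$ is supported at $u_0$, a contradiction. If $u_0=\infty$, then after a base change on $T$ the normalized pull-back of the triple cover is $w^3=\prod(u-a_i(t))$. This surface is smooth above $(\infty,0)$, and resolving its map to $X$ gives a rational curve through $x$, again a contradiction.

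So the limit is a non-constant morphism $\gamma_0$ with $\gamma_0(\infty)=y$ and $\gamma_0^*B=A$. As $A\in W'$, the pull-back of $X$ by $\gamma_0$ has at most three branch points after normalization. This gives a curve of genus at most one through $x$, contrary to the choice of $x$. \qed

\end{document}
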